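\documentclass[a4paper,12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\RP{{\mathbb{RP}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\title[Central limit theorems for random real algebraic sets]{Central limit theorems for the components of random real algebraic sets with general coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60F05, 14P25, 60G60}

\begin{document}

\begin{abstract}
We prove a central limit theorem for the number of connected components of the real zero set of a system of Kostlan or Weyl polynomials, in every dimension and codimension. The coefficients are iid and are only assumed to have mean zero and variance one. The limiting variance is positive and does not depend on their law. The same holds jointly for the numbers of components of prescribed isotopy types. The proof combines a variance bound for large components, obtained by exploring them, with a transversality estimate valid for discrete coefficients.
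\end{abstract}
\maketitle

\section{Introduction}

Fix integers $1\le r\le d$ and a real random variable $\xi$ with
$$\E\xi=0,\qquad \E\xi^2=1 .$$
Let $\xi_\alpha$ be independent random vectors in $\R^r$ whose coordinates are independent copies of $\xi$. We study two systems of $r$ random equations: the Weyl system and the Kostlan (or Kostlan--Shub--Smale) system,
$$W_n(x)=\sum_{\alpha\in\N^d,\ |\alpha|\le n}\frac{\xi_\alpha}{\sqrt{\alpha!}}\,x^\alpha ,\qquad
P_n(x)=\sum_{\alpha\in\N^{d+1},\ |\alpha|=n}\sqrt{\frac{n!}{\alpha!}}\;\xi_\alpha\, x^\alpha .$$
Their real zero sets lie in $\R^d$ and $\RP^d$, respectively. We are interested in the number of connected components. For $d=1$ this is the number of real roots. For $d=2$ and $r=1$ it is the number of components of a real plane curve, the first invariant in Hilbert's sixteenth problem.

In one variable, the first central limit theorem is Maslova's \cite{Mas}, for Kac polynomials. O.~Nguyen and Vu \cite{NV} extended it to weights of polynomial growth. Gaussian Kostlan polynomials were treated by Dalmao \cite{Dal}, and Gaussian Weyl polynomials by Do and Vu, whose theorem is our starting point.

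\begin{theorem}[Do--Vu \cite{DV}]\label{t.DV}
Let $d=1$ and let $\xi$ be Gaussian. The number of real roots of $W_n$ is asymptotically normal, with variance $(2\kappa+o(1))\sqrt n$, where $\kappa=0.18198\ldots$
\end{theorem}

Tao and Vu \cite{TV} showed that local statistics of the roots are universal. This does not determine the fluctuations of the total count. For trigonometric polynomials, for instance, the variance depends on $\E\xi^4$ \cite{BCP}. Aguirre and H.~Nguyen \cite{AN} recently proved the central limit theorem for Weyl polynomials in one variable with symmetric subgaussian coefficients; see also \cite{ANW}.

In several variables the theory has been developed mainly for Gaussian coefficients. For $r=d$, the central limit theorem for Kostlan systems is due to Armentano, Aza\"\i s, Dalmao and Le\'on \cite{AADL}. For $r<d$ the count is no longer local, and there is no Kac--Rice formula for it. Its law of large numbers for hypersurfaces was proved by Nazarov and Sodin \cite{NS09,NS16}. First order results for prescribed topological types were obtained by Gayet and Welschinger \cite{GW}, Sarnak and Wigman \cite{SW}, and Lin \cite{Lin}. On fluctuations, the closest earlier result is the following special case of \cite{BMM}.

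\begin{theorem}[Beliaev--McAuley--Muirhead]
Let $r=1$ and let $\xi$ be Gaussian. The number of components of $\{W_\infty=0\}$ contained in $[-R,R]^d$ is asymptotically normal, with variance asymptotic to a positive multiple of $R^d$.
\end{theorem}

Other topological functionals of stationary Gaussian scalar fields are treated in \cite{HL,McA}.

We prove the central limit theorem for all $d$ and $r$, under no assumption on $\xi$ beyond those of the classical central limit theorem. We also allow the components to be counted according to their shape. Call a component of a zero set \emph{regular} if it is compact and the differential of the system has rank $r$ along it. A \emph{weight} is a function $w$, with values in $[-1,1]$, on the ambient isotopy classes of compact connected submanifolds of codimension $r$. A regular component $C$ is counted with weight $w(C)$, and every other component with some fixed weight in $[-1,1]$. The constant weight $1$ gives the total number of components. We regard $\R^d$ as an affine chart of $\RP^d$, so that a weight on $\RP^d$ restricts to a weight on $\R^d$.

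\begin{theorem}\label{t.kostlan}
Let $N_n$ be the weighted number of components of $\{P_n=0\}\subset\RP^d$, let $m_n$ be a median of $N_n$, and let $v_n=\mathrm{vol}(\RP^d)\,n^{d/2}$. There are constants $\mu(w)$ and $\sigma(w)$ such that, as $n\to\infty$,
$$\frac{m_n}{v_n}\to\mu(w),\qquad \frac{N_n-m_n}{\sqrt{v_n}}\to N\big(0,\sigma(w)^2\big)\quad\text{in distribution}.$$
The constants depend only on $d$, $r$ and the restriction of $w$ to $\R^d$. In particular they do not depend on the law of $\xi$.

If $\xi$ has a bounded density, then also $\E N_n=m_n+o(\sqrt{v_n})$ and $\Var N_n=(\sigma(w)^2+o(1))v_n$.
\end{theorem}

\begin{theorem}\label{t.weyl}
Let $R\to\infty$ and $(R+R^{2/3})^2\le n\le\infty$. All conclusions of Theorem~\ref{t.kostlan} hold, with the same constants, for the weighted number of components of $\{W_n=0\}$ contained in the open ball $B_R\subset\R^d$, with $\mathrm{vol}(B_R)$ in place of $v_n$.
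\end{theorem}

A regular component in $\R^d$ has trivial normal bundle. This is the only obstruction to a positive variance.

\begin{theorem}\label{t.pos}
We have $\sigma(w)>0$ if and only if $w(\Sigma)\ne0$ for some compact connected submanifold $\Sigma\subset\R^d$ of codimension $r$ with trivial normal bundle.
\end{theorem}

Applying these theorems to linear combinations of weights gives the following.

\begin{corollary}
The number of components of $\{P_n=0\}$, centered at a median and divided by $n^{d/4}$, converges to a nondegenerate normal law. If $\Sigma_1,\dots,\Sigma_k$ are as in Theorem~\ref{t.pos} and pairwise non-isotopic in $\RP^d$, then the numbers of components isotopic to them, normalized in the same way, converge jointly to a normal law with nonsingular covariance matrix. The limits do not depend on the law of $\xi$.
\end{corollary}

This covers the ovals of a random plane curve, the components of a random surface with a given genus, and the components of a random space curve with a given knot type. The coefficients may be random signs, and they may be skewed or have no moment of order greater than two. For $d=1$ and $w=1$ we have $\sigma^2=\kappa$.

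The results have three limitations. For general $\xi$ we center at a median, because near the coordinate points of $\RP^d$ (or the origin of $\R^d$) we control the number of components only in probability. For Weyl systems we do not count the components outside $B_R$. Finally, weights must be bounded, so higher Betti numbers are not covered.

\section{A sketch of the proof and the plan of the paper}

After rescaling, both systems converge near a typical point to the Bargmann--Fock field $G:\R^d\to\R^r$. Its coordinates are independent centered Gaussian fields with covariance $e^{-|x-x'|^2/2}$. This identifies the contribution of the components of bounded size, provided that small perturbations rarely change the topology. We prove such stability from a bound on the characteristic function of the system and its gradient, which holds up to stretched exponential frequencies.

The main difficulty is the large components. Those of size about $L$ have density roughly $1/L$ at most. This suffices for a law of large numbers, but their number may still be far larger than the fluctuations we are studying. The martingale argument of \cite{BMM} uses that, in one fixed stationary field, the effect of a local change converges as the domain grows. Our fields vary with $n$, and their local limit does not tell whether two long pieces of the zero set join far away.

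We show instead that the components of size about $L$ contribute variance at most $L^{-1/2+o(1)}$ per unit volume. Spread the weight of each such component over the component. The density $X_x$ at a point $x$ is then of order $1/L$, and it can be computed by following the zero set and reading about $L$ independent blocks of coefficients. Each block read changes the conditional expectation of the count by a bounded amount, up to logarithms, and these changes are orthogonal. So the covariance of $X_x$ with the count is about $\sqrt L/L$ at most. Square root cancellation along an exploration goes back to Aizenman, Kesten and Newman \cite{AKN}, and the form we use is close to an inequality of O'Donnell and Servedio \cite{OS}. No information on percolation of the zero set is needed, which is why the codimension plays no role.

Near the coordinate points the system is not approximately Gaussian, and it may be singular with positive probability. There we show that the limiting power series has at most an isolated complex singularity, which makes the number of nearby components tight.

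\subsection*{Plan of the paper}
Section~\ref{s.trans} proves the transversality estimates and Section~\ref{s.local} the local bounds for the number of components. In Section~\ref{s.clt} we deduce Theorems~\ref{t.kostlan} and~\ref{t.weyl} from an approximation result, which is proved in Section~\ref{s.large}. Theorem~\ref{t.pos} is proved in Section~\ref{s.pos}. A standard isotopy lemma is proved in Appendix~\ref{s.iso}.

\subsection*{Notation}
We treat both models at once, writing $F=\sum_\alpha\xi_\alpha u_\alpha$ for the normalized system on a manifold $M$.
\begin{itemize}
\item In the Weyl case $D=d$, $M=\R^d$, $\Lambda=B_R$, $V=\{0\}$, and $u_\alpha(x)=e^{-|x|^2/2}x^\alpha/\sqrt{\alpha!}$.
\item In the Kostlan case $D=d+1$, $R=\sqrt n$, and $M=\Lambda$ is the sphere of radius $R$ in $\R^D$ modulo $\pm1$. The set $V$ consists of the $d+1$ coordinate points, and $u_\alpha(x)=R^{-n}\sqrt{n!/\alpha!}\,x^\alpha$. For odd $n$, $F$ is defined on $M$ only up to sign. This affects nothing below.
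\end{itemize}
Let $N$ be the weighted number of components of $Z(F)=\{F=0\}$ contained in $\Lambda$, and let $|\Lambda|\asymp R^d$ be the volume of $\Lambda$. Put $\varrho(x)=\dist(x,V)$. \emph{If $\xi$ has a bounded density, we take instead $V=\emptyset$ and $\varrho=\infty$.}

We write $x^+=(|x_1|,\dots,|x_D|)$ and $\sqrt\alpha=(\sqrt{\alpha_1},\dots,\sqrt{\alpha_D})$. The \emph{mirror images} of $x$ are the points $x'\in M$ with $(x')^+=x^+$. If $|x^+-y^+|\le t$, then $y$ is within distance $2t$ of a mirror image of $x$. Fix a maximal $1$-separated subset of $M$, whose elements we call \emph{net points}. Open balls in $M$ are denoted by $B(x,t)$.

The parameter $R$ is always large. Positive constants $c,C$, and those implied by $\lesssim$ and $O(\cdot)$, depend only on $d$, $r$ and the law of $\xi$, unless a subscript shows otherwise.

\section{Transversality of the zero set}\label{s.trans}

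\subsection{Uniform estimates for $F$}
We use the following chart at $x\in M$. In the Weyl case it is $y\mapsto x+y$, and we set
$$U_\alpha(y)=e^{-|x|^2/2-x\cdot y}(x+y)^\alpha/\sqrt{\alpha!}.$$
In the Kostlan case it is $y\mapsto R(x+y)/|x+y|$ for $y\perp x$, and we set
$$U_\alpha(y)=R^{-n}\sqrt{n!/\alpha!}\,(x+y)^\alpha .$$
Here $x^\perp$ is identified with $\R^d$ by a rotation in $SO(d+1)$. Since rotations are isotopic to the identity, weights can be computed in the chart. In the chart, $F$ is the product of the holomorphic map $\sum\xi_\alpha U_\alpha$ and the positive \emph{chart factor} $e^{-|y|^2/2}$ or $(1+|y|^2/n)^{-n/2}$. For complex $y$ we have $\sum|U_\alpha(y)|^2\le e^{|y|^2}$.

\begin{lemma}\label{l.tail}
Let $x\in M$ and $t\ge0$, and let $A$ be a set of indices with $|\sqrt\alpha-x^+|\ge t$ for all $\alpha\in A$. Then
$$\E\sup_{y\in\C^d,\ |y|\le10}\Big|\sum_{\alpha\in A}\xi_\alpha U_\alpha(y)\Big|^2+\E\Big\|\sum_{\alpha\in A}\xi_\alpha u_\alpha\Big\|_{C^2(B(x,8))}^2\lesssim e^{-ct^2}.$$
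In particular, $|u_\alpha(x)|+|\nabla u_\alpha(x)|\lesssim e^{-c|\sqrt\alpha-x^+|^2}$.
\end{lemma}

\begin{proof}
For complex $|y|\le20$ we have $|U_\alpha(y)|^2\le e^{|y|^2}p(\alpha)$, where $p$ is a product of Poisson laws or a multinomial law. The means $\lambda_i$ of its coordinates satisfy $\sqrt{\lambda_i}=|x_i|+O(1)$. A Poisson or binomial variable $k$ with mean $\lambda$ obeys $\P(|\sqrt k-\sqrt\lambda|\ge s)\le2e^{-s^2}$, by the Chernoff bound and the inequality $k\log(k/\lambda)-k+\lambda\ge(\sqrt k-\sqrt\lambda)^2$. Hence $\sum_{\alpha\in A}|U_\alpha(y)|^2\lesssim e^{-ct^2}$. The mean value inequality for holomorphic functions bounds the first term, and Cauchy's estimates bound the second.
\end{proof}

The covariance of each coordinate of $F$ is
\begin{equation}\label{e.cov}
\sum_\alpha u_\alpha(x)u_\alpha(x')=e^{-|x-x'|^2/2}\quad\text{or}\quad (x\cdot x'/n)^n
\end{equation}
for the Weyl series and the Kostlan system, respectively. For Weyl polynomials and $x$ at bounded distance from $\Lambda$, the missing indices satisfy $|\sqrt\alpha-x^+|\ge R^{2/3}/2$. So \eqref{e.cov} and its first derivatives in each variable hold there up to $o(1)$. In all cases the covariance matrix of $(F(x),\nabla F(x))$ is $I+o(1)$.

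\subsection{A small ball estimate}

\begin{lemma}\label{l.ball}
Let $\dist(x,\Lambda)\le10$, let $\lambda\in\R^r$ be a unit vector, and let $E\subset T_xM$ be a subspace of dimension $k\ge0$. For $h>\exp(-\varrho(x)^{1/4})$,
$$\P\big(|F(x)|+|\nabla_E(\lambda\cdot F)(x)|\le h\big)\lesssim h^{r+k},$$
where $\nabla_E$ is the projection of the gradient onto $E$.
\end{lemma}

\begin{proof}
Let $J=(F(x),\nabla_E(\lambda\cdot F)(x))\in\R^{r+k}$. Suppose first that $\xi$ has a bounded density. By \cite[Theorem 1.1]{RV}, an orthogonal projection of rank $m$ of a vector with independent coordinates, whose densities are at most $b$, has density at most $(Cb)^m$. Apply this to a finite partial sum of $J$ with covariance at least $I/4$. We see that $J$ has a bounded density, as required.

In general we may assume that $\varrho=\varrho(x)$ is large. For $\tau=(\tau_0,\tau')\in\R\times T_xM$ put $a_\alpha=\tau_0u_\alpha(x)+\tau'\cdot\nabla u_\alpha(x)$. We claim that
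\begin{equation}\label{e.chf}
\prod_\alpha|\E e^{ia_\alpha\xi}|\le e^{-|\tau|^2/8}+e^{-c\sqrt\varrho}\qquad\text{for }|\tau|<\exp(\varrho^{1/4}).
\end{equation}
By continuity we may assume that no coordinate of $x$ vanishes. Then $a_\alpha=u_\alpha(x)\ell(\alpha)$ for an affine function $\ell$. Choose $\eta>0$ such that $|\E e^{ia\xi}|\le e^{-a^2/4}$ for $|a|\le\eta$. If all $|a_\alpha|\le\eta$, then \eqref{e.chf} follows from $\sum a_\alpha^2\ge|\tau|^2/2$.

Suppose that $|a_\beta|>\eta$ for some $\beta$. After permuting coordinates we have $|x_1|\gtrsim\varrho$, and in the Kostlan case also $|x_2|\gtrsim\varrho$. Let $e=\pm e_1$ in the Weyl case and $e=\pm(e_1-e_2)$ in the Kostlan case. Choose the sign so that $|\ell(\beta+je)|$ is nondecreasing for $j\ge0$. By Lemma~\ref{l.tail}, $|a_\alpha|>\eta$ implies $|\sqrt\alpha-x^+|\lesssim\varrho^{1/8}$. So we may replace $\beta$ by the last index on this half-line with $|a_\beta|>\eta$.

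For $0\le j\le\sqrt\varrho$ the point $\alpha=\beta+je$ is still in the index set, and $|\sqrt\alpha-x^+|\le\sqrt\varrho$. From
$$\Big|\frac{u_{\alpha+e_1}(x)}{u_\alpha(x)}\Big|=\frac{|x_1|}{\sqrt{\alpha_1+1}}\qquad\text{or}\qquad\Big|\frac{u_{\alpha+e_1-e_2}(x)}{u_\alpha(x)}\Big|=\frac{|x_1|}{\sqrt{\alpha_1+1}}\,\frac{\sqrt{\alpha_2}}{|x_2|}$$
we obtain $|a_{\alpha+e}|\ge(1-C\varrho^{-1/2})|a_\alpha|$. Thus $\eta/2\le|a_{\beta+je}|\le\eta$ for $1\le j\le c\sqrt\varrho$. These factors give \eqref{e.chf}.

The modulus of the characteristic function of $J$ at $(s,t)\in\R^r\times E$ is the product of the left sides of \eqref{e.chf} for $\tau=(s_i,\lambda_it)$, $1\le i\le r$. One of these vectors has norm at least $|(s,t)|/\sqrt r$. Esseen's concentration inequality \cite{Ess} now gives
$$\P(|J|\le h)\lesssim h^{r+k}\int_{|\theta|<1/h}|\E e^{i\theta\cdot J}|\,d\theta\lesssim h^{r+k}\big(1+e^{2d\varrho^{1/4}-c\sqrt\varrho}\big)\lesssim h^{r+k}.\qedhere$$
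\end{proof}

\subsection{Good points}
Let $(\psi_z)$ be a smooth partition of unity indexed by the net points, with $\psi_z$ supported in $B(z,2)$ and $|\nabla\psi_z|\lesssim1$. Define the finite range approximation
$$F^K=\sum_z\psi_z\sum_{|\sqrt\alpha-z^+|\le K}\xi_\alpha u_\alpha .$$
Group the coefficients into independent \emph{blocks} $\omega_b=(\xi_\alpha:\lfloor\sqrt\alpha\rfloor=b)$, $b\in\Z^D$. The restriction of $F^K$ to $B(x,t)$ depends only on the blocks with $|b-x^+|\le t+K+C$.

For a smooth map $f$ with values in $\R^r$ put
$$\delta_f(y)=|f(y)|+\min_{|\lambda|=1}|\nabla(\lambda\cdot f)(y)| .$$
This vanishes exactly at the singular zeros of $f$. From now on $K\ge K_0$, where $K_0$ is a large constant. A net point $z$ is \emph{$K$-good} if the following conditions hold on $B(z,4)$.
\begin{enumerate}
\item[(G1)] $\delta_F\ge e^{-K}$.
\item[(G2)] $F$ is within $e^{-K^{3/2}}$ in $C^1$ of a map which, in the chart at $z$, is the chart factor times a polynomial map of degree at most $K^2$.
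\item[(G3)] $F$ is within $e^{-K^{3/2}}$ in $C^1$ of $F^K$.
\item[(G4)] (Weyl case only.) $|F(y)|+|\nabla_{y^\perp}(\lambda\cdot F)(y)|\ge e^{-K}$ for all unit vectors $\lambda$ and all $y$ with $\big||y|-R\big|\le e^{-2K}$.
\end{enumerate}
At a point of a regular component farthest from the origin, some $\nabla(\lambda\cdot F)$ is radial. So (G4) keeps such points at distance more than $e^{-2K}$ from $\partial B_R$. The use of quantitative transversality to stabilize component counts comes from \cite{NS09}.

\begin{lemma}\label{l.good}
If $\dist(z,\Lambda)\le5$ and $K\le\varrho(z)^{1/5}$, then $z$ is $K$-good with probability $1-O(e^{-cK})$.
\end{lemma}

\begin{proof}
Let $b=e^{K/(4d)}$ and $h=e^{-K}$. By Lemma~\ref{l.tail} and Markov's inequality, with probability $1-O(e^{-cK})$ condition (G3) holds, $\|F\|_{C^2(B(z,8))}\le b$, and $|\sum\xi_\alpha U_\alpha|\le b$ on the complex ball of radius $10$. The Taylor polynomial of degree $\lfloor K^2\rfloor$ then has error $O(be^{-cK^2})$ in $C^1$ on the ball of radius $5$. This gives (G2).

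Take $h$-nets of $B(z,4)$ and of the unit sphere of $\R^r$. They give $O(h^{-(d+r-1)})$ pairs $(y,\lambda)$. If (G1) fails on the above event, one of these pairs satisfies $|F(y)|+|\nabla(\lambda\cdot F)(y)|\le Cbh$. By Lemma~\ref{l.ball} this has probability
$$\lesssim h^{-(d+r-1)}(bh)^{d+r}\le e^{-K/2}.$$
For (G4) the set of points $y$ has an $h$-net of size $O(h^{-(d-1)})$, and we argue in the same way with $E=y^\perp$.
\end{proof}

\section{Local bounds for the number of components}\label{s.local}

For a net point $z$, let $\nu(f,z)$ be the number of components of $Z(f)\cap B(z,3)$ that meet $\overline{B(z,1)}$. It bounds the number of components of $Z(f)$ meeting $\overline{B(z,1)}$.

\begin{lemma}\label{l.nu}
Suppose that (G1) and (G2) hold at $z$, and that $f$ is smooth and within $e^{-K^{3/2}}$ of $F$ in $C^1(B(z,4))$. Then $\nu(f,z)\le K^{5d}$.
\end{lemma}

\begin{proof}
Let $p$ be the approximating map in (G2), and let $S=Z(p)\cap\overline{B(z,2)}$. In the chart, $S$ is the projection of a real algebraic subset of $\R^{d+1}$ defined by equations of degree at most $K^2$. A subset of $\R^m$ defined by equations of degree at most $k$ has at most $k(2k-1)^{m-1}$ components \cite{Mil}. So $S$ has at most $(2K^2)^{d+1}\le K^{5d}$ components. Lemma~\ref{l.iso} gives a diffeomorphism $\Phi$ with
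$$Z(f)\cap\overline{B(z,1)}\subset\Phi(S)\subset Z(f)\cap B(z,3).\qedhere$$
\end{proof}

When $\xi$ has a bounded density, Lemma~\ref{l.good} applies for every $K$. In that case all moments of $\nu(F,z)$ are bounded uniformly in $z$ and $R$, and almost surely $F$ has no singular zero near $\Lambda$. For general $\xi$ the neighborhood of $V$ needs a separate argument. Set
$$\rho=(\log R)^{11},$$
and let $N_V$ be the number of components of $Z(F)$ that meet $\{\varrho\le\rho+1\}$.

\begin{proposition}\label{p.vertex}
$N_V/R^{d/2}\to0$ in probability.
\end{proposition}

We need a smoothness result for the limiting power series. For power series in one variable with iid coefficients, a statement of this kind appears in \cite{MY}.

\begin{lemma}\label{l.smooth}
Let $f_1,f_2,\dots$ be independent copies of the scalar Weyl series $W_\infty$ on $\C^d$. Almost surely, for every $k$, the differential of $(f_1,\dots,f_k)$ has rank $k$ at every zero of this map in $\C^d\setminus\{0\}$. The same holds with $f_k$ replaced by $f_k-f_k(0)$.
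\end{lemma}

\begin{proof}
We use induction and condition on $f_1,\dots,f_{k-1}$. Their common zeros in $\C^d\setminus\{0\}$ form a complex manifold $X$. It is a countable union of compact sets, on each of which some coordinate does not vanish. Let $S$ be such a set, with $y_1\ne0$ on $S$, say. Let $\mathcal E$ be the set of entire functions whose restriction to $X$ has a singular zero in $S$. We must show that $\P(f_k\in\mathcal E)=0$.

Fix $b>1$ such that $p=\P(1/b\le|\xi-\xi'|\le b)>0$, where $\xi'$ is an independent copy of $\xi$. We claim that for each entire function $g$ there is $m_0(g)$ such that
\begin{equation}\label{e.flip}
g+a\,y_1^m/\sqrt{m!}\notin\mathcal E\qquad\text{for }m\ge m_0(g),\quad 1/b\le|a|\le b .
\end{equation}
Indeed, at a singular zero in $S$ of the function in \eqref{e.flip} we would have
$$0<|g|\le bC_S^m/\sqrt{m!},\qquad |d(g|_X)|\le C_S\,m|g| .$$
The {\L}ojasiewicz gradient inequality \cite{Loj} and compactness give $\theta<1$ and $\epsilon>0$, depending on $g$ and $S$, such that $|d(g|_X)|\ge\epsilon|g|^\theta$ at all points of $S$ where $|g|\le\epsilon$. For large $m$ these inequalities are incompatible.

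Let $f_k^{(m)}$ be obtained from $f_k$ by resampling the coefficient $\xi_{me_1}$. Let $J_m$ be the event that this coefficient changes by an amount between $1/b$ and $b$ in modulus. Approximating $\{f_k\in\mathcal E\}$ by events depending on finitely many coefficients, we find
$$\lim_{m\to\infty}\P\big(J_m,\ f_k^{(m)}\in\mathcal E\big)=p\,\P(f_k\in\mathcal E).$$
By \eqref{e.flip}, the probability on the left is at most $\P(m_0(f_k)>m)$, which tends to zero. The constant term of $f_k$ played no role in this argument.
\end{proof}

\subsection{Proof of Proposition~\ref{p.vertex}}
Fix a large $\rho_0$. By Lemma~\ref{l.good}, every net point with $\rho_0-1\le\varrho(z)\le\rho+2$ is $\varrho(z)^{1/5}$-good, outside an event whose probability tends to zero as $\rho_0\to\infty$, uniformly in $R$. By Lemma~\ref{l.nu}, only $O(\rho^{2d})$ components then meet $\{\rho_0\le\varrho\le\rho+1\}$. It remains to show that, for $v\in V$, the number of components meeting $B(v,\rho_0)$ is tight.

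After relabeling the coefficients, $Z(F)$ is given in the chart at $v$ by the zeros of
$$f_n(y)=\sum_{\alpha\in\N^d}c_{n,\alpha}\,\xi_\alpha\frac{y^\alpha}{\sqrt{\alpha!}},\qquad 0\le c_{n,\alpha}\le1,\quad \lim_{n\to\infty}c_{n,\alpha}=1 .$$
Using the same coefficients for all $n$, we have $f_n\to f=W_\infty$ locally uniformly on $\C^d$, almost surely. Let $g$ be an independent scalar Weyl series with its constant term removed. Fix a sample for which the conclusion of Lemma~\ref{l.smooth} holds for $f$ and for $(f,g)$. We show that the number of components of $Z(f_n)\cap\R^d$ meeting $\{|y|\le2\rho_0\}$ stays bounded.

Consider the complex analytic set
$$\Gamma=\{y\in\C^d:\ f(y)=0,\ \operatorname{rank}d(f,g)(y)\le r\}.$$
It is defined by functions $E_j$, namely the coordinates of $f$ and the minors of order $r+1$. The origin is not a limit point of $\Gamma$. Otherwise $\Gamma$ would contain a nonconstant holomorphic arc through $0$. Away from $0$ on this arc $df$ has rank $r$, so $dg$ is a combination of its rows. Hence $g=g(0)=0$ on the arc, which contradicts Lemma~\ref{l.smooth} for $(f,g)$.

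By the analytic Nullstellensatz there are an integer $k\ge1$ and holomorphic functions $a_{ij}$ such that $y_i^k=\sum_ja_{ij}E_j$ for $1\le i\le d$, near a small closed ball $\{|y|\le\epsilon\}$. Let $E_{j,n}$ be the functions $E_j$ formed with $f_n$ in place of $f$. By Rouch\'e's theorem in several variables, for large $n$ the map $(\sum_ja_{ij}E_{j,n})_{i\le d}$ has at most $k^d$ zeros in this ball. (See \cite{Chi,GR} for these facts.) On a real component of $Z(f_n)$ contained in the ball, $g$ attains its maximum, and all $E_{j,n}$ vanish at that point. So there are at most $k^d$ such components.

The remaining components meet the real shell $\{\epsilon\le|y|\le2\rho_0\}$, in which $f$ has no singular zero. By the implicit function theorem, every point of the shell has a neighborhood in which $Z(f_n)$ is connected or empty for all large $n$. Finitely many of these neighborhoods cover the shell. \qed

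\section{Proof of Theorems~\ref{t.kostlan} and~\ref{t.weyl} assuming a finite range approximation}\label{s.clt}

\subsection{Decomposition by size}
For a compact connected set $C\subset M$ put
$$\varphi_C(x)=(1-\dist(x,C))_+,\qquad s(C)=\int_M\varphi_C(x)\,dx .$$
We call $s(C)$ the \emph{size} of $C$. A maximal $1$-separated subset of $C$ has $O(s(C))$ points. Therefore $s(C)\gtrsim1$, and the diameter of $C$, the volume of its $2$-neighborhood, and the number of net points in that neighborhood are all $O(s(C))$.

Below, $L$ and $K$ are powers of two. Fix functions $g_L\ge0$, $L=1,2,4,\dots$, with sum $1$ on $(0,\infty)$. We take $g_L$ to be $O(1/L)$-Lipschitz and supported in $[L/2,2L]$, or in $[0,2]$ if $L=1$. Let
$$\chi(C)=\min\{1,(\dist(C,V)-\rho)_+\}\cdot1_{\{C\subset\Lambda\}}$$
and
\begin{equation}\label{e.X}
X_x^L(f)=\sum_C w(C)\,\chi(C)\,g_L(s(C))\,\frac{\varphi_C(x)}{s(C)},
\end{equation}
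where $C$ runs over the regular components of $Z(f)$. This vanishes unless $\dist(x,\Lambda)\le1$ and $L\le L_*$, for a suitable $L_*\asymp R^d$.

Call a regular component $C$ of $Z(F^K)$ \emph{tame} if $\nu(F^K,z)\le K^{5d}$ for every net point $z$ within distance $1$ of $C$. Whatever the coefficients are, a unit ball meets only $O(K^{5d})$ tame components. Let $X_x^{L,K}$ be the sum \eqref{e.X} over the tame components of $Z(F^K)$. Then
\begin{equation}\label{e.Xbound}
|X_x^{L,K}|\lesssim K^{5d}/L,
\end{equation}
and $X_x^{L,K}$ depends only on the blocks with $|b-x^+|\lesssim L+K$. Its integral is
\begin{equation}\label{e.YLK}
Y^{L,K}=\int_MX_x^{L,K}dx=\sum_{C\text{ tame}}w(C)\,\chi(C)\,g_L(s(C)).
\end{equation}
Let $K_L$ be the least power of two with $K_L\ge K_0+(\log L)^2$, and let $K_*=K_{L_*}\asymp(\log R)^2$. Define
$$Y=\sum_{L\le L_*}Y^{L,K_*},\qquad T_x^K=\sum_{L\le K}X_x^{L,K},\qquad S_K=\int_MT^K_x\,dx .$$
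The next proposition says that $Y$ is a substitute for $N$, and that $Y$ is close to $S_K$ for a large fixed $K$.

\begin{proposition}\label{p.approx}
Let $K\le K_*$ be larger than a suitable constant.
\begin{enumerate}
\item[(i)] For every $A$, we have $|N-Y|\le N_V+1$ with probability $1-O_A(R^{-A})$.
\item[(ii)] For every $x$, we have $|T_x^K-\sum_{L\le K}X_x^L(F)|\lesssim e^{-cK}$ with probability $1-O(e^{-cK})$.
\item[(iii)] $\Var(Y-S_K)^{1/2}\lesssim K^{-1/5}R^{d/2}$ and $|\E(Y-S_K)|\lesssim K^{-1/5}R^d$.
\end{enumerate}
\end{proposition}

\subsection{The mean and the variance}
Call $x\in\Lambda$ \emph{typical} if all its coordinates exceed $\sqrt R$ in modulus and, in the Weyl case, $|x|\le R-\sqrt R$. The other points within distance $1$ of $\Lambda$ have volume $o(R^d)$.

\begin{lemma}\label{l.limit}
Let $x=x(R)$ be typical. As $R\to\infty$, the maps $F$, written in the charts at the distinct mirror images of $x$, converge jointly in law in $C^1_{\rm loc}(\R^d)$ to independent copies of $G$.
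\end{lemma}

\begin{proof}
The bound $\sum|U_\alpha(y)|^2\le e^{|y|^2}$ gives tightness of the holomorphic maps $\sum\xi_\alpha U_\alpha$. The mirror images are at distance at least $\sqrt R$ from each other in $M$, so the covariances converge by \eqref{e.cov}. For $y$ at bounded distance from a mirror image, the Poisson or multinomial law $u_\alpha(y)^2$ has a marginal with variance $\gtrsim R$. Hence $\max_\alpha|u_\alpha(y)|\to0$. Since the coefficients are iid with finite variance, Lindeberg's theorem gives convergence of the finite dimensional distributions.
\end{proof}

Fix $K$. Let $H_x(f)$ be the sum $\sum_{L\le K}X_x^L(f)$, computed with $\chi=1$ and then truncated to the interval $[-K^{6d},K^{6d}]$. It depends only on $f$ in $B(x,CK)$. By Lemma~\ref{l.iso}, $H_x$ is continuous under local $C^1$ convergence of the map and of the metric, at every map without singular zeros. Almost surely $G$ is such a map, since it has the law of the normalized Gaussian Weyl series. By Proposition~\ref{p.approx}(ii) and \eqref{e.Xbound},
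\begin{equation}\label{e.TH}
\|T_y^K-H_y(F)\|_2\lesssim e^{-cK}
\end{equation}
for all $y$ within distance $O(K)$ of a typical point, when $R$ is large.

There is a constant $C_0=C_0(d)$ such that $T^K_x$ and $T^K_y$ are independent unless $y$ is within distance $C_0K$ of a mirror image of $x$. In
$$\Var S_K=\iint\Cov(T_x^K,T_y^K)\,dy\,dx$$
we restrict to such $y$, discard the atypical $x$ at a cost $o(R^d)$, and apply \eqref{e.TH}. By Lemma~\ref{l.limit} and bounded convergence, the mirror images other than $x$ contribute $o(1)$ to the inner integral. The ball around $x$ contributes $\gamma_K+o(1)$, where
$$\gamma_K=\int_{|y|\le C_0K}\Cov\big(H_0(G),H_y(G)\big)\,dy .$$
This is uniform in $x$, because Lemma~\ref{l.limit} applies to every sequence of typical points. Thus
\begin{equation}\label{e.varS}
\limsup_{R\to\infty}\Big|\frac{\Var S_K}{|\Lambda|}-\gamma_K\Big|\lesssim e^{-cK},\qquad
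\limsup_{R\to\infty}\Big|\frac{\E S_K}{|\Lambda|}-\E H_0(G)\Big|\lesssim e^{-cK}.
\end{equation}
Proposition~\ref{p.approx}(iii), used for one value of $K$, gives $\Var Y\lesssim R^d$. Used for general $K$, it shows that \eqref{e.varS} holds for $Y$ with error $O(K^{-1/5})$. As $Y$ does not depend on $K$, the limits $\sigma(w)^2=\lim_K\gamma_K$ and $\mu(w)=\lim_K\E H_0(G)$ exist, and
\begin{equation}\label{e.varY}
\Var Y=(\sigma(w)^2+o(1))|\Lambda|,\qquad\E Y=(\mu(w)+o(1))|\Lambda| .
\end{equation}
Both constants are defined in terms of $G$ and the restriction of $w$ to $\R^d$ alone.

\subsection{Asymptotic normality}
For fixed $K$ the variables $T_x^K$ are bounded. The joint cumulant of $T^K_{x_1},\dots,T^K_{x_k}$ vanishes if they split into two independent groups. So it vanishes unless all $x_i^+$ are within distance $O(kK)$ of $x_1^+$. Hence the $k$th cumulant of $S_K$ is $O_{k,K}(R^d)$, and the cumulants of order $k\ge3$ of $(S_K-\E S_K)/\sqrt{|\Lambda|}$ tend to zero. By \eqref{e.varS}, every subsequential limit of this variable is centered normal with variance $\gamma_K+O(e^{-cK})$. Letting $K\to\infty$ and using Proposition~\ref{p.approx}(iii), we obtain
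$$\frac{Y-\E Y}{\sqrt{|\Lambda|}}\to N(0,\sigma(w)^2).$$
By Propositions~\ref{p.vertex} and~\ref{p.approx}(i), $(N-\E Y)/\sqrt{|\Lambda|}$ has the same limit. In particular every median of $N$ is $\E Y+o(\sqrt{|\Lambda|})$.

If $\xi$ has a bounded density, then $N_V=0$. Moreover $\|N\|_4\lesssim R^d$ by the moment bound for $\nu(F,z)$, and $|Y|\lesssim R^dK_*^{5d}$ by \eqref{e.Xbound}. So Proposition~\ref{p.approx}(i) gives $\|N-Y\|_2\lesssim1$, and the statements on $\E N$ and $\Var N$ follow from \eqref{e.varY}. This proves Theorems~\ref{t.kostlan} and~\ref{t.weyl}. \qed

\section{Variance estimates for large components}\label{s.large}

\subsection{Exploring the zero set}

\begin{lemma}\label{l.explore}
Let $X$ and $Y$ be functions of finitely many independent variables. Suppose that changing one variable changes $Y$ by at most $\Delta$. Suppose also that $|X|\le a$, and that $X$ can be computed by reading at most $q$ variables, each chosen according to the values read before it. Then $|\Cov(X,Y)|\le a\Delta\sqrt q$.
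\end{lemma}

\begin{proof}
Let $Y_j$ be the conditional expectation of $Y$ given the first $j$ readings, kept constant once the reading stops. Given these readings, the unread variables are independent and have their original laws. So $Y_j$ is the average of $Y$ over the unread variables, and $|Y_{j+1}-Y_j|\le\Delta$. Martingale increments are orthogonal, whence $\|Y_q-Y_0\|_2\le\Delta\sqrt q$. Finally, $\Cov(X,Y)=\E[X(Y_q-Y_0)]$.
\end{proof}

\begin{lemma}\label{l.large}
$\Var Y^{L,K}\lesssim K^CL^{-1/2}R^d$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{l.explore} to $X_x^{L,K}$ and $Y^{L,K}$, as functions of the blocks.

Changing one block changes $F^K$ only on a set covered by $O(K^d)$ unit balls. A tame component at distance more than $5$ from this set remains a tame component. Before and after the change there are $O(K^{6d})$ other tame components. By \eqref{e.YLK} we may take $\Delta\lesssim K^{6d}$, independently of $L$.

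We now describe how to compute $X_x^{L,K}$. To \emph{inspect} a net point $z$ is to read the $O(K^D)$ blocks that determine $F^K$ on $B(z,4)$. First inspect the net points within distance $2$ of $x$. For each of them with $\nu(F^K,z)\le K^{5d}$, list the local components counted by $\nu(F^K,z)$. The list has $O(K^{5d})$ entries, and every tame component meeting $B(x,1)$ contains one of them.

For each entry $P$, attached to the net point $z$, start with $A=\{z\}$ and repeat the following step. Let $C_A$ be the component of $Z(F^K)\cap\bigcup_{z'\in A}B(z',3)$ containing $P$. If some net point outside $A$ is within distance $1$ of $C_A$, inspect the first such point in a fixed ordering and add it to $A$. If there is none, stop. Abandon the entry after $C_1L$ steps, where $C_1$ is a large constant.

Suppose that the component $C\supset P$ of $Z(F^K)$ is regular and $s(C)\le2L$. All points of $A$ are within distance $1$ of $C$, so the procedure stops before the entry is abandoned. At that time every point of $C_A$ is within distance $1$ of $A$. Thus $C_A$ is both closed and open in $C$, and $C_A=C$. Conversely, if the procedure stops at a set $C_A$ along which $dF^K$ has rank $r$, then $C_A$ is a regular component. Its tameness and its term in \eqref{e.X} are determined by the blocks read. So the procedure finds exactly the terms of $X_x^{L,K}$, and we may take $q\lesssim K^{5d+D}L$.

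Together with \eqref{e.Xbound} this gives
$$\Var Y^{L,K}=\int_M\Cov(X_x^{L,K},Y^{L,K})\,dx\lesssim R^d\cdot\frac{K^{5d}}L\cdot K^{6d}\cdot\sqrt{K^{5d+D}L}.\qedhere$$
\end{proof}

\subsection{Comparison of $F$ and $F^K$}
Let $\Omega=\{y:\dist(y,\Lambda)\le1,\ \varrho(y)\ge\rho-1\}$. Since $K_*\le(\rho-4)^{1/5}$, Lemma~\ref{l.good} applies to all net points within distance $3$ of $\Omega$ and all $K\le K_*$.

\begin{lemma}\label{l.compare}
Let $U=\Omega\cap\overline{B(x,C_2L)}$, where $C_2$ is a large constant. If every net point within distance $3$ of $U$ is $K$-good, then $|X_x^L(F)-X_x^{L,K}|\lesssim e^{-K}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l.iso} on $U$ to $F$ and $F^K$, with $\epsilon=e^{K-K^{3/2}}$. Every component that contributes to one of the two sums lies in $U$. The isotopy pairs it with a regular component of the other zero set, which also lies in $U$. By Lemma~\ref{l.nu} there are $O(K^{5d})$ such pairs, and the member of each pair that belongs to $Z(F^K)$ is tame.

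The two members have the same weight, and their Hausdorff distance is at most $2\epsilon<e^{-2K}$. By (G4), both or neither are contained in $\Lambda$. Their values of $\chi$ and of $\varphi_C(x)$ differ by $O(\epsilon)$, and the ratio of their sizes is $1+O(\epsilon)$. So the two sums differ by $O(K^{5d}\epsilon)$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.approx}}
With probability $1-O(R^de^{-cK_*})$, all net points within distance $3$ of $\Omega$ are $K_*$-good. On this event, every component contained in $\Lambda$ and not counted by $N_V$ is regular and has $\chi=1$. Hence
$$\Big|N-\sum_{L\le L_*}\int_MX_x^L(F)\,dx\Big|\le N_V .$$
By Lemma~\ref{l.compare} the sum equals $Y+O(R^d(\log R)e^{-K_*})$. This proves (i).

Let $K_L\le K\le K_*$, so that $L\le e^{\sqrt K}$. The hypothesis of Lemma~\ref{l.compare} fails with probability $O(L^de^{-cK})$, which is $O(e^{-cK})$ after decreasing $c$. For large $K$, all $L\le K$ satisfy $K_L\le K$, and (ii) follows.

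For $K_L\le K<K_*$ we apply Lemma~\ref{l.compare} with $K$ and with $2K$, and use \eqref{e.Xbound} on the exceptional event. This gives
\begin{equation}\label{e.step}
\|X_x^{L,2K}-X_x^{L,K}\|_2\lesssim e^{-cK}.
\end{equation}
The differences in \eqref{e.step} at $x$ and at $y$ are independent unless $|x^+-y^+|\lesssim L+K$. Therefore, again after decreasing $c$,
\begin{equation}\label{e.stepvar}
\Var(Y^{L,2K}-Y^{L,K})\lesssim R^de^{-cK}.
\end{equation}
Now write
$$Y-S_K=\sum_{L\le K}(Y^{L,K_*}-Y^{L,K})+\sum_{K<L\le L_*}(Y^{L,K_*}-Y^{L,K_L})+\sum_{K<L\le L_*}Y^{L,K_L}.$$
In the first two sums we telescope and use \eqref{e.stepvar}. In the third we use Lemma~\ref{l.large}. By the triangle inequality,
$$\frac{\Var(Y-S_K)^{1/2}}{R^{d/2}}\lesssim Ke^{-cK}+\sum_{L>K}\big(e^{-cK_L}+K_L^CL^{-1/4}\big)\lesssim K^{-1/5}.$$
The bound for the mean follows from the same decomposition, using \eqref{e.step} and \eqref{e.Xbound}. \qed

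\section{Positivity of the variance}\label{s.pos}

We prove Theorem~\ref{t.pos}. If $w$ vanishes on all submanifolds of $\R^d$ with trivial normal bundle, then $H_x(G)=0$, and so $\sigma(w)=0$. Conversely, suppose that $\sigma(w)=0$. As in \cite{BMM}, we test the count against Cameron--Martin shifts. Our shifts are periodic and are chosen to produce a given isotopy type.

Write $G=q*\mathcal W$, where $\mathcal W$ is an $\R^r$-valued white noise and $q(x)=(2/\pi)^{d/4}e^{-|x|^2}$. Let $h:\R^d\to\R^r$ be bounded. In each chart, $q*h$ is the chart factor times a holomorphic map which is $O(\|h\|_\infty)$ for $|y|\le10$. A deterministic shift also preserves the density bound used in Lemma~\ref{l.ball}. So the proof of Lemma~\ref{l.good} gives (G1) and (G2) for $G+q*h$, at any net point, with probability $1-O(e^{-cK})$ for all $K\ge\|h\|_\infty$. By Lemma~\ref{l.nu},
\begin{equation}\label{e.nushift}
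\|\nu(G+q*h,z)\|_2\lesssim(1+\|h\|_\infty)^{5d}.
\end{equation}
Let $Q=(0,\ell)^d$, where $\ell$ is a large integer. Write $N(f,S)$ for the weighted number of components of $Z(f)$ contained in $S$.

\begin{lemma}\label{l.shift}
If $\sigma(w)=0$, then for every bounded $h$,
$$\E N\big(G+q*(h1_Q),Q\big)=\E N(G,Q)+O_h(\ell^{d-1/2}).$$
\end{lemma}

\begin{proof}
Fix $\ell$ and let $R\to\infty$. For $a\in\ell\Z^d\cap B_{R/2}$ let $Q_a=a+Q$ and $h_a=(h1_Q)(\cdot-a)$. The variables $\Psi_a=\exp(\langle\mathcal W,h_a\rangle-\|h_a\|_2^2/2)$ are iid with finite variance. By the Cameron--Martin formula,
$$\Delta_a:=\E N(G+q*h_a,B_R)-\E N(G,B_R)=\Cov\big(N(G,B_R),\Psi_a\big).$$
The Gaussian case of Theorem~\ref{t.weyl} gives $\Var N(G,B_R)=o(R^d)$. By Cauchy--Schwarz, $\sum_a\Delta_a=o(R^d)$, so the average of the $\Delta_a$ tends to zero. By stationarity it now suffices to prove, uniformly in $a$ and in large $R$, that
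\begin{equation}\label{e.delta}
\Delta_a=\E N(G+q*h_a,Q_a)-\E N(G,Q_a)+O_h(\ell^{d-1/2}).
\end{equation}

Put $t(y)=\dist(y,Q_a)$. Let $\Theta$ be the least integer $\ge\sqrt\ell$ such that $G$ satisfies (G1) and (G4), with $K=t(z)$, at all net points $z\in B_{R+4}$ with $t(z)\ge\Theta$. By Lemma~\ref{l.good}, $\P(\Theta>j)\lesssim\ell^de^{-cj}$ for integers $j\ge\sqrt\ell$. We have $|q*h_a|+|\nabla(q*h_a)|\lesssim_he^{-t^2/2}$. So Lemma~\ref{l.iso} applies to $G$ and $G+q*h_a$ on $\overline{B_{R+1}}\cap\{t\ge\Theta+3\}$, with $\epsilon(y)=e^{-t(y)^2/4}$. Near $\partial B_R$ we have $t\asymp R$, and the isotopy moves points by at most $e^{-cR^2}$. By (G4) it preserves the property of being contained in $B_R$.

The isotopy therefore matches the components counted in $B_R$ for the two fields, except for some that come within distance $\Theta+5$ of $Q_a$. Each of these is either contained in $Q_a$ or meets the shell $\{t\le\Theta+5\}\setminus Q_a$. By \eqref{e.nushift} and Cauchy--Schwarz, the expected number of components meeting the shell is
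$$\lesssim_h\sum_z\P(z\text{ is within distance $1$ of the shell})^{1/2}\lesssim\ell^{d-1/2}.$$
This proves \eqref{e.delta}.
\end{proof}

Let $\Sigma\subset\R^d$ be compact and connected, of codimension $r$ and with trivial normal bundle. After an isotopy it has a tubular neighborhood $\Sigma\times\{t\in\R^r:|t|<3\}$ inside $(0,1)^d$. Let $0\le\theta\le1$ be smooth, equal to $1$ on $[0,3/2]$ and to $0$ on $[2,\infty)$. Consider the map equal to
$$\theta(|t|)\,(|t|^2-1,t_2,\dots,t_r)+(1-\theta(|t|))\,e_1$$
in the tube and to $e_1$ in the rest of the unit cube, and extend it periodically. Its zero set in the cube is $\Sigma\times\{\pm e_1\}$, which consists of two regular components isotopic to $\Sigma$. By Lemma~\ref{l.iso} this description persists under small $C^1$ perturbations. So it holds for a trigonometric polynomial $p_2$ and for all maps $C^1$-close to $p_2$. Let $p_0=e_1$, which has no zeros. The Fourier transform of $q$ does not vanish, so $p_k=q*h_k$ for trigonometric polynomials $h_k$, $k=0,2$.

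Let $\lambda$ be large, let $\ell$ be large in terms of $\lambda$, and consider $G+\lambda q*(h_k1_Q)$. Take a unit lattice cube in $Q$ at distance at least $\sqrt\ell$ from $\partial Q$. Near this cube $q*(h_k1_Q)$ is $C^1$-close to $p_k$, and $G/\lambda$ is small in $C^1$ with probability $1-O_\Sigma(e^{-c_\Sigma\lambda^2})$. On that event the cube meets exactly $k$ components. They lie in its interior and are isotopic to $\Sigma$. On the complementary event, and for the other cubes, we use \eqref{e.nushift}. This yields
$$\ell^{-d}\,\E N\big(G+\lambda q*(h_k1_Q),Q\big)=k\,w(\Sigma)+O_\Sigma(\lambda^{5d}e^{-c_\Sigma\lambda^2/2})+O_{\Sigma,\lambda}(\ell^{-1/2}).$$
By Lemma~\ref{l.shift}, the left sides for $k=0$ and $k=2$ differ by $O_{\Sigma,\lambda}(\ell^{-1/2})$. Letting $\ell\to\infty$ and then $\lambda\to\infty$, we conclude that $w(\Sigma)=0$. \qed

\appendix

\section{Stability of zero sets}\label{s.iso}

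The following is a quantitative form of a standard isotopy argument; compare \cite{NS16,BMM}. We take the $C^1$ norm of a map $f$ to be the supremum of $|f|+\|df\|$.

\begin{lemma}\label{l.iso}
Let $U\subset M$ be closed. Let $f_0,f_1$ be smooth $\R^r$-valued maps on the $1$-neighborhood of $U$, and suppose that on this neighborhood
$$\delta_{f_0}>0,\qquad|f_1-f_0|+\|d(f_1-f_0)\|\le\epsilon\,\delta_{f_0}$$
for a function $\epsilon\le1/10$. Then there is an isotopy of $M$, with speed at most $2\epsilon(y)$ at $y$, whose final map $\Phi$ has the following property. For all $y$ within distance $1/4$ of $U$,
$$f_0(y)=0\iff f_1(\Phi(y))=0,\qquad f_1(y)=0\iff f_0(\Phi^{-1}(y))=0 .$$
In particular, $\Phi$ takes each compact component of $Z(f_0)$ in $U$ to a regular component of $Z(f_1)$, and $\Phi^{-1}$ does the same in the other direction.
\end{lemma}

\begin{proof}
Let $f_t=(1-t)f_0+tf_1$, so that $\delta_{f_t}\ge\frac9{10}\delta_{f_0}$. The matrix $A_t=df_t\,df_t^*+|f_t|^2I$ is therefore invertible. Put
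$$v_t=-df_t^*A_t^{-1}(f_1-f_0).$$
The singular value decomposition of $df_t$ gives $|v_t|\le\sqrt2\,|f_1-f_0|/\delta_{f_t}\le2\epsilon$. Multiply $v_t$ by a cutoff supported in the $1$-neighborhood of $U$ and equal to $1$ on its $1/2$-neighborhood, and take the flow. A trajectory $y_t$ that starts or ends within distance $1/4$ of $U$ stays where the cutoff is $1$. Along it,
$$\frac d{dt}f_t(y_t)=|f_t(y_t)|^2\,A_t^{-1}(f_1-f_0).$$
By Gronwall's inequality, $f_t(y_t)$ vanishes either for all $t\in[0,1]$ or for none. The field $v_t$ is unchanged when both maps change sign, so the argument also applies to odd maps on the sphere.
\end{proof}

\end{document}
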